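\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{eg}[thm]{Example}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\la}{\langle}
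\newcommand{\ra}{\rangle}

\title{The Convergence Problem for Parabolic Master Equations:\\ Sharp Rate and Selection of Optimal Controls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A mean field control problem may have many optimizers, and its master equation then need not have a classical solution. We determine the behavior of the $N$-particle problems in this situation, for smooth rewards, strongly convex control costs, and no concavity in the measure. The values converge uniformly at the rate $N^{-1}\log N$, and this rate is sharp. This holds with controlled drift and volatility, and also, with controlled drift, in the path dependent setting. Because the error is smaller than the central limit scale, we can solve the selection problem. In the state dependent case, with a smooth Hamiltonian and initial states sampled from any law of full support, the whole sequence of optimal empirical flows converges in law, however many optimizers there are. The limit is the optimizer whose initial adjoint state has the largest pairing with the Gaussian fluctuation of the sample. Convergence can fail for a Dirac initial law and for path dependent rewards. Finally, with common noise, we obtain the rate $N^{-1+\e}$ for every $\e>0$.
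\end{abstract}

\noindent{\bf Keywords.} Master equation, mean field control, closed-loop controls, convergence rate, selection principle, path dependence, common noise

\medskip
\noindent{\it 2020 AMS Mathematics subject classification:} 49N80, 93E20, 35R15, 49L25, 60F05

\section{Introduction}

Mean field control replaces the optimization of $N$ interacting diffusions by the optimization of one flow of probability measures. The value $V$ of the limit problem is governed by what Wu \& Zhang \cite{WZ} call a parabolic master equation, in our case
\begin{equation}\label{master}
\pa_tV+\int H\big(x,\pa_\mu V,\pa_x\pa_\mu V\big)\,\mu(dx)+F(\mu)=0,\qquad V(T,\mu)=G(\mu).
\end{equation}
When $F$ and $G$ are not concave there can be several optimal controls, and $V$ develops kinks. A viscosity theory for such equations was proposed in \cite{WZ}. For later comparison principles see Cosso, Gozzi, Kharroubi, Pham, \& Rosestolato \cite{CGKPR}, Zhou, Touzi, \& Zhang \cite{ZTZ}, and Bayraktar, Ekren, He, \& Zhang \cite{BEHZ}. Wellposedness leaves open two questions about the particle system which (\ref{master}) is meant to describe. How accurately does $V$ approximate the $N$-particle value $V^N$? When there are several optimizers, does the optimally controlled system converge, and to which of them?

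Lacker \cite{Lacker} and Djete, Possama\"i, \& Tan \cite{DPT} proved that the values converge and that limits along subsequences are mixtures of optimizers. If $V$ is smooth the error is $O(N^{-1})$, see Germain, Pham, \& Warin \cite{GPW}. Without this hypothesis, Cardaliaguet, Daudin, Jackson, \& Souganidis \cite{CDJS} obtained an algebraic rate, allowing common noise, and Daudin, Delarue, \& Jackson \cite{DDJ} reached $N^{-1/2}$ for regular data. As far as we know, this has remained the best uniform bound for general Hamiltonians, even for $C^\infty$ data. Cardaliaguet \& Souganidis \cite{CS} proved propagation of chaos on an open dense set where the optimizer is unique and stable. Cardaliaguet, Jackson, Mimikos-Stamatopoulos, \& Souganidis \cite{CJMS} obtained the rate $N^{-1}$ locally in that set. When there are several optimizers, the convergence results known to us in this literature concern special symmetric models, see Delarue \& Foguen Tchuendom \cite{DFT} and Cecchin \& Dianetti \cite{CD}.

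The first purpose of this paper is to find the true rate. We prove in Theorem \ref{thm-rate} that
\begin{equation}\label{rate}
-\frac CN\ \le\ V^N(t,\bx)-V\Big(t,\frac1N\sum_{i=1}^N\delta_{x_i}\Big)\ \le\ \frac{C\log N}N\qquad\mbox{for all }(t,\bx),\ N\ge2,
\end{equation}
and both bounds are attained. Drift and volatility are both controlled, and nothing is assumed about the set of optimizers. Theorem \ref{thm-path} gives the same rate for path dependent problems with controlled drift. The finite dimensional counterpart of (\ref{rate}) is the vanishing viscosity rate $\e|\log\e|$ of Chaintron \& Daudin \cite{ChD} and Cirant \& Goffi \cite{CG}, whose constants grow with the dimension. For a purely quadratic cost, $V^N$ is a free energy, and (\ref{rate}) is close to the Laplace asymptotics of Bolthausen \cite{Bolthausen}. No such representation is available for the problems considered here.

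The second purpose is to solve the selection problem. Let the initial states be independent with a law $m$ of full support, and let $\zeta$ be the Gaussian limit of $\sqrt N(\mu^N_0-m)$. Each optimal flow $z$ starting from $m$ has an adjoint state $u^z$. Theorem \ref{thm-select} shows that the optimal empirical flows converge in law, along the whole sequence, to
\[
z^*=\mathop{\rm argmax}_{z\ \rm optimal}\ \la u^z_0,\zeta\ra,
\]
and that this maximizer is almost surely unique. For instance, if there are exactly two optimizers, each is chosen with probability $1/2$, whether or not the problem has a symmetry. The proof needs an error in (\ref{rate}) which is $o(N^{-1/2})$. Similar Gaussian tie-breaking is known in stochastic programming, see Shapiro \cite{Shapiro}, and for disordered mean field Gibbs measures, see Iacobelli \& K\"ulske \cite{IK}. We show that every tie is broken by a unique continuation argument of Lions \& Malgrange \cite{LM} type, as used for potential games by Briani \& Cardaliaguet \cite{BC}.

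Our proof of (\ref{rate}) does not regularize $V$. The control cost dominates the lack of concavity in all but finitely many directions. Fixing these directions on a grid gives polynomially many auxiliary problems, each with a classical verification function, and we choose among them after observing the particles. This choice anticipates the noise. However, after one common martingale is subtracted, each stochastic integral is controlled by the corresponding loss in the Hamiltonian, so the choice costs only $N^{-1}\log N$. The grid is in the spirit of Chatterjee \& Dembo \cite{CDe}, and the last step resembles the offset bounds of Liang, Rakhlin, \& Sridharan \cite{LRS}.

The third purpose is to treat common noise. The preceding argument then fails, because the choice of a grid point would anticipate the common noise. Instead, we reveal all the idiosyncratic noises in advance and replace their effect on the empirical measure by an absolutely continuous correction with conditional mean zero. This gives the rate $N^{-1+\e}$ in Theorem \ref{thm-common}. The exponent $1$ is optimal, but we do not obtain the exact logarithm there.

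Throughout, the particles live on the torus, interact through the rewards, and have a fully controlled drift. Dynamics whose coefficients depend on the law are not covered.

Section \ref{sect-setting} introduces the problem and constructs optimal closed-loop controls. The rate is proved in Section \ref{sect-rate} and the selection principle in Section \ref{sect-select}. Section \ref{sect-common} deals with common noise.

\section{Mean field control with closed-loop controls}\label{sect-setting}

\subsection{The setting}
Let $\T^d:=\R^d/2\pi\mathbb{Z}^d$, let $\cP$ be the set of probability measures on $\T^d$, and put $\mu_\bx:=\frac1N\sum_i\delta_{x_i}$. We write $\|\cdot\|_n$ for the norm of the Sobolev space $H^n(\T^d)$, $n\in\mathbb Z$. Set $k:=\lfloor d/2\rfloor+1$, so that $H^{n+k}\subset C^n$, and fix an integer $s\ge2k+5$. The positive constants $c,C$ may change from line to line. They never depend on $N$, on the initial condition, or on the control.

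An action is a pair $a=(b,\Sigma)\in A:=\R^d\times\cS$, where $\cS$ is a nonempty compact convex set of symmetric positive definite matrices. Its generator is $a\cdot D\f$, where $D\f:=(\pa_x\f,\pa_{xx}\f)$.

\begin{assum}\label{assum}
(i) $L:\T^d\times A\to\R$ is continuous, and $a\mapsto L(x,a)-\kappa|a|^2$ is convex for some $\kappa>0$. The derivative $\pa_bL$ exists and is Lipschitz in $a$, uniformly in $x$. Moreover, $|L(x,a)-L(x',a)|\le C(1+|b|)|x-x'|$.

(ii) $F,G:\cP\to\R$ have linear functional derivatives $\delta_mF,\delta_mG:\cP\to H^s$, which are Lipschitz continuous for the norms $\|\cdot\|_{-s}$ and $\|\cdot\|_s$.
\end{assum}

For $q=(p,\gamma)$, let $H(x,q):=\sup_{a\in A}[a\cdot q-L(x,a)]$. By strong convexity the maximizer $\hat a(x,q)$ is unique, Lipschitz in $q$, and locally $\frac12$-H\"older in $x$. It satisfies $\pa_bL(x,\hat a)=p$, hence $|\hat a|\le C(1+|p|)$. Therefore
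\begin{equation}\label{gap}
Q(x,a,q):=H(x,q)-a\cdot q+L(x,a)\ \ge\ c\,|a-\hat a(x,q)|^2+c\,|p-\pa_bL(x,a)|^2 .
\end{equation}

We use the weak formulation. A {\it control} consists of a filtered probability space, a Brownian motion $W$, a progressively measurable $A$-valued process $a=(b,\Sigma)$ with $\E\int|b_t|^2dt<\infty$, and an adapted process $X$ with
\[
dX_t=b_t\,dt+\sqrt{2\Sigma_t}\,dW_t .
\]
An {\it $N$-particle control} consists of $N$ such triples $(W^i,a^i,X^i)$ in one filtration, in which $(W^1,\dots,W^N)$ is a standard Brownian motion. Thus $a^i$ may depend on all the particles. With $m_r$ the law of $X_r$ and $\mu^N_r:=\frac1N\sum_i\delta_{X^i_r}$, define
\begin{align*}
V(t,m)&:=\sup_{m_t=m}\Big[\int_t^TF(m_r)\,dr+G(m_T)-\E\int_t^TL(X_r,a_r)\,dr\Big],\\
V^N(t,\bx)&:=\sup_{X^i_t=x_i}\E\Big[\int_t^TF(\mu^N_r)\,dr+G(\mu^N_T)-\frac1N\sum_i\int_t^TL(X^i_r,a^i_r)\,dr\Big].
\end{align*}
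We write the proofs for the initial time $0$, which we drop from the notation. For an initial time $t$, one freezes the states on $[0,t]$ and integrates $F$ and $L$ over $[t,T]$ only. The constants are unaffected.

Flows of measures will be viewed as points of the Hilbert space
\[
\sE:=L^2\big([0,T],\,dt+\delta_T;\,H^{-s}\big),
\]
with norm $|\cdot|$. Let $\cD:=C([0,T];\cP)$, a bounded convex subset of $\sE$, and let $\Phi(z):=\int_0^TF(z_t)dt+G(z_T)$. Then $\Phi$ has a bounded Lipschitz gradient on $\cD$, and for some $K>0$,
\begin{equation}\label{C11}
\big|\Phi(z')-\Phi(z)-\la\nabla\Phi(z),z'-z\ra\big|\le K|z'-z|^2,\qquad z,z'\in\cD .
\end{equation}
A control has a flow $z:=(m_t)_t$, a cost $\ell:=\E\int_0^TL\,dt$, and the reward $\Phi(z)-\ell$. An $N$-particle control has a random flow $z^N:=(\mu^N_t)_t$, a random cost $\ell^N:=\frac1N\sum_i\int_0^TL(X^i_t,a^i_t)dt$, and the reward $J^N:=\E[\Phi(z^N)-\ell^N]$.

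\subsection{Linear rewards}
Each $y\in\sE$ is represented by a pair $(f,g)\in L^2(0,T;H^s)\times H^s$, through $\la y,z\ra=\int_0^T\la f_t,z_t\ra dt+\la g,z_T\ra$. The linear reward $\la y,z\ra$ leads to the equation
\begin{equation}\label{HJB}
\pa_tu+H(x,Du)+f=0,\qquad u_T=g .
\end{equation}
In this subsection $|y|\le R$, and the constants may depend on $R$.

\begin{lem}\label{lem-HJB}
(i) Equation (\ref{HJB}) has a solution $u^y$, absolutely continuous in $t$, such that $Du^y$ and the feedback $a^y:=\hat a(\cdot,Du^y)$ are bounded in a parabolic H\"older space $C^{\beta/2,\beta}$.

Denote by $z^y(m)$ and $\ell^y(m)$ the flow and the cost of the diffusion with generator $a^y\cdot D$ and initial law $m$.

(ii) If $H\in C^\infty$, then $u^y_t$ is bounded in $C^{k+4}$, the map $y\mapsto u^y_0\in H^k$ is continuous, and
\begin{equation}\label{flowLip}
|z^y(m)-z^y(m')|\le C\|m-m'\|_{-k}.
\end{equation}
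\end{lem}

\begin{proof}
(i) The function $h_t:=g+\int_t^Tf_r\,dr$ is bounded in $C^{1/2}([0,T];C^{k+5})$. For $w:=u-h$, equation (\ref{HJB}) becomes
\begin{equation}\label{Bellman}
\pa_tw+\sup_a\big[a\cdot Dw+a\cdot Dh-L(x,a)\big]=0,\qquad w_T=0 .
\end{equation}
First restrict the supremum to $|b|\le n$. We use the Evans--Krylov theorem in its Schauder form \cite{Wang,Lieberman}: a uniformly parabolic Bellman equation with bounded constant coefficients, uniformly H\"older free terms and smooth terminal data has a solution in $C^{1+\beta/2,2+\beta}$, with $\beta>0$ and the norm controlled by these data.

By verification, $u=w+h$ is the value function of the restricted problem. It is bounded independently of $n$, so optimal controls satisfy $\E\int|b|^2dt\le C$. Using the same control from two initial points gives $|\pa_xu|\le C$, again independently of $n$. Since $|\hat a|\le C(1+|p|)$, the restriction is inactive for some $n=n(R)$. The regularity of $a^y$ follows, after decreasing $\beta$, and its martingale problem is well posed.

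(ii) Differentiate (\ref{Bellman}) up to $k+2$ times in $x$ and apply the linear Schauder estimates. This bounds $u^y_t$ in $C^{k+4}$. It also shows that the transition operators of $a^y\cdot D$ are bounded from $H^s$ to $H^k$, which is (\ref{flowLip}). As a value function, $u^y_0$ is Lipschitz in $y$ for the uniform norm. Continuity in $H^k$ follows by interpolation.
\end{proof}

Given an $N$-particle control, introduce
\[
\cR^y:=\frac1N\sum_i\int_0^TQ\big(X^i_t,a^i_t,Du^y_t(X^i_t)\big)dt,\qquad
M:=\frac1N\sum_i\int_0^T\pa_bL(X^i_t,a^i_t)\cdot\sqrt{2\Sigma^i_t}\,dW^i_t .
\]
Note that $\E M=0$ and that $M$ does not depend on $y$.

\begin{lem}\label{lem-path}
There is a compact set $\cB\subset\sE$, depending only on $R$ and the data, such that every $N$-particle control starting from $\bx$ satisfies
\begin{align}
\la y,z^N\ra-\ell^N&=\la u^y_0,\mu_\bx\ra-\cR^y+M+M^y,\label{verif}\\
z^N-z^y(\mu_\bx)&=\rho^y+\eta^y .\label{fluct}
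\end{align}
Here $M^y$ is a stochastic integral whose quadratic variation is at most $C\cR^y/N$, and
\[
\rho^y\in\sqrt{\cR^y}\,\cB,\qquad \E\eta^y=0,\qquad \E\exp\big(cN|\eta^y|^2\big)\le C .
\]
\end{lem}

\begin{proof}
It\^o's formula for $u^y_t(X^i_t)$ gives (\ref{verif}) with
\[
M^y:=\frac1N\sum_i\int_0^T\big[\pa_xu^y_t(X^i_t)-\pa_bL(X^i_t,a^i_t)\big]\cdot\sqrt{2\Sigma^i_t}\,dW^i_t .
\]
The bound on its quadratic variation follows from (\ref{gap}).

Let $S_{r,t}$ be the transition operators of $a^y\cdot D$. It\^o's formula for $r\mapsto S_{r,t}\f(X^i_r)$ gives (\ref{fluct}) with
\begin{align}
\la\f,\rho^y_t\ra&:=\frac1N\sum_i\int_0^t\big[a^i_r-a^y_r(X^i_r)\big]\cdot DS_{r,t}\f(X^i_r)\,dr,\label{Duhamel}\\
\la\f,\eta^y_t\ra&:=\frac1N\sum_i\int_0^t\pa_xS_{r,t}\f(X^i_r)\cdot\sqrt{2\Sigma^i_r}\,dW^i_r .\nonumber
\end{align}
By the Schauder estimates, $S_{r,t}$ is bounded on $C^{2+\beta/2}$, and $\|S_{t,t'}\f-\f\|_{C^{2+\beta/2}}\le C|t'-t|^{\beta/4}\|\f\|_{C^3}$. With (\ref{gap}) and the Cauchy--Schwarz inequality, we see that $\rho^y$ has norm at most $C\sqrt{\cR^y}$ in $C^{\beta/4}([0,T];H^{1-s})$. This space embeds compactly in $\sE$.

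Finally, $\eta^y$ is the terminal value of a continuous $\sE$-valued martingale with quadratic variation at most $C/N$. It\^o's formula for $\cosh(\lambda|\cdot|)$ gives $\E\cosh(\lambda|\eta^y|)\le e^{C\lambda^2/N}$ for all $\lambda$, which implies the last bound.
\end{proof}

Take $N=1$, condition on $X_0$, and take expectations. For every control with initial law $m$ we obtain
\begin{equation}\label{stable}
\la y,z\ra-\ell+c\,|z-z^y(m)|^2\ \le\ \la u^y_0,m\ra\ =\ \la y,z^y(m)\ra-\ell^y(m).
\end{equation}

\subsection{Optimal closed-loop controls}

\begin{lem}\label{lem-exist}
Let $\Psi$ be $\Phi$, or $\Phi$ minus a continuous quadratic function on $\sE$. Every maximizing sequence for $\Psi(z)-\ell$, over controls with initial law $m$, has a subsequence along which $(z,\ell)$ converges to $(z^y(m),\ell^y(m))$, for some $y$ with $y=\nabla\Psi(z^y(m))$.
\end{lem}

\begin{proof}
Along such a sequence $\E\int|b|^2dt$ is bounded, so the flows are equicontinuous. Hence a subsequence converges to some $(z,\ell)\in\cD\times\R$. Put $y:=\nabla\Psi(z)$. The attainable pairs form a convex set, since one may choose between two controls by tossing a coin at time $0$. Differentiating along the segment from $(z,\ell)$ to $(z^y(m),\ell^y(m))$ gives
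\[
\la y,z^y(m)\ra-\ell^y(m)\le\la y,z\ra-\ell .
\]
Inequality (\ref{stable}) passes to the limit. Together these give $z=z^y(m)$ and $\ell=\ell^y(m)$.
\end{proof}

We write $J^y(m):=\Phi(z^y(m))-\ell^y(m)$ for the reward of the feedback $a^y$. The lemma shows that $V(m)=\max_yJ^y(m)$. In particular, restricting to closed-loop controls does not change $V$.

\section{The rate of convergence}\label{sect-rate}

\subsection{The state dependent case}

\begin{thm}\label{thm-rate}
Under Assumption \ref{assum}, the estimate (\ref{rate}) holds.
\end{thm}

We deduce it from a statement about arbitrary controls. Up to a small error, each of them is dominated and tracked by a mixture of mean field feedbacks. From now on,
\[
R:=\sup_\cD|\nabla\Phi|+4K\sup_{z\in\cD}|z| .
\]

\begin{prop}\label{prop-main}
For every $N\ge2$ and every $N$-particle control starting from $\bx$, there is a random variable $y$, taking finitely many values in $\{|y|\le R\}$, such that
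\begin{equation}\label{main}
J^N+c\,\E\Big[|z^N-z^y(\mu_\bx)|^2+\big|y-\nabla\Phi(z^y(\mu_\bx))\big|^2\Big]\ \le\ \E\big[J^y(\mu_\bx)\big]+\frac{C\log N}N .
\end{equation}
\end{prop}

\begin{proof}
All mean field controls below start from $\mu_\bx$, which we omit.

{\it Step 1.} Let $\cB$ be the compact set of Lemma \ref{lem-path}. Choose an orthogonal projection $\Pi$ of finite rank in $\sE$ such that, with $\Pi^\perp:=I-\Pi$,
\begin{equation}\label{Pi}
2K|\Pi^\perp\rho|^2\le\tfrac14\qquad\mbox{for all }\rho\in\cB .
\end{equation}
Let $\Theta\subset\Pi\cD$ be an $N^{-1/2}$-net of $\Pi\cD$ with at most $N^C$ points. For $\theta\in\Theta$, apply Lemma \ref{lem-exist} to
\[
\Phi^\theta(z):=\Phi(z)-K|\Pi z-\theta|^2 .
\]
We obtain a deterministic $y=y(\theta)$ with
\begin{equation}\label{ytheta}
y=\nabla\Phi(z^y)-2K(\Pi z^y-\theta).
\end{equation}
In particular $|y|\le R$. This bound does not involve $\Pi$, so the choice (\ref{Pi}) is not circular.

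{\it Step 2.} By (\ref{C11}), for $y=y(\theta)$ and all $z\in\cD$,
\[
\Phi^\theta(z)\le\Phi^\theta(z^y)+\la y,z-z^y\ra+K|\Pi^\perp(z-z^y)|^2 .
\]
Take $z=z^N$. Using $\Phi^\theta\le\Phi$, (\ref{verif}), and the equality in (\ref{stable}), we get
\begin{equation}\label{key}
\Phi(z^N)-\ell^N-M\le J^y+K|\Pi z^N-\theta|^2+M^y-\cR^y+K|\Pi^\perp(z^N-z^y)|^2 .
\end{equation}
By (\ref{fluct}) and (\ref{Pi}), for $c$ small,
\[
K|\Pi^\perp(z^N-z^y)|^2\le\tfrac14\cR^y+2K|\eta^y|^2,\qquad c\,|z^N-z^y|^2\le\tfrac14\cR^y+|\eta^y|^2 .
\]
Put $\Xi^\theta:=M^y-\frac12\cR^y+(2K+1)|\eta^y|^2$. Almost surely, for all $\theta\in\Theta$ simultaneously,
\begin{equation}\label{key2}
\Phi(z^N)-\ell^N-M+c\,|z^N-z^{y(\theta)}|^2\le J^{y(\theta)}+K|\Pi z^N-\theta|^2+\Xi^\theta .
\end{equation}

{\it Step 3.} The quadratic variation of $M^y$ is at most $C\cR^y/N$. So, for a small constant $\lambda>0$, the variable $\exp(2\lambda N[M^y-\frac12\cR^y])$ is dominated by a stochastic exponential. With the bound on $\eta^y$ and the Cauchy--Schwarz inequality, this gives $\E e^{\lambda N\Xi^\theta}\le C$. By Jensen's inequality,
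\begin{equation}\label{max}
\E\max_{\theta\in\Theta}\Xi^\theta\le\frac1{\lambda N}\log\sum_{\theta\in\Theta}\E e^{\lambda N\Xi^\theta}\le\frac{C\log N}N .
\end{equation}
Now let $\theta$ be a point of $\Theta$ nearest to $\Pi z^N$, and let $y:=y(\theta)$. Then $|\Pi z^N-\theta|^2\le1/N$, and (\ref{ytheta}) gives $|y-\nabla\Phi(z^y)|\le2K(|z^N-z^y|+N^{-1/2})$. Taking expectations in (\ref{key2}) proves (\ref{main}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rate}]
The upper bound follows from (\ref{main}), since $J^y\le V$. For the lower bound, let $a^y$ be optimal from $\mu_\bx$, and let the particles use this feedback independently. Then $\E z^N=z^y$, $\E\ell^N=\ell^y$, and $\E|z^N-z^y|^2\le C/N$. By (\ref{C11}), $J^N\ge V(\mu_\bx)-C/N$.
\end{proof}

\subsection{The path dependent case}
Let $\Omega:=C([0,T];\T^d)$ and consider $dX_t=b_t\,dt+dW_t$. In this subsection $\sE$ is any separable Hilbert space.

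\begin{assum}\label{assum-path}
(i) $L(t,\omega,b)$ is progressively measurable and $C^2$ in $b$, with $cI\le\pa_{bb}L\le CI$. The functions $L(t,\omega,0)$ and $\pa_bL(t,\omega,0)$ are bounded.

(ii) $\psi:\Omega\to\sE$ is bounded and continuous, and $\Phi:\sE\to\R$ has a Lipschitz gradient.
\end{assum}

Define $V$ and $V^N$ by maximizing $\Phi(z)-\ell$ and $\E[\Phi(z^N)-\ell^N]$, where now
\[
z:=\E\psi(X),\qquad z^N:=\frac1N\sum_i\psi(X^i).
\]
This includes smooth functions of the laws of running maxima and of time averages.

\begin{thm}\label{thm-path}
Under Assumption \ref{assum-path}, we have $-C/N\le V^N(\bx)-V(\mu_\bx)\le CN^{-1}\log N$ for all $N\ge2$ and all $\bx$.
\end{thm}

\begin{proof}
Let $\cD$ be a closed ball containing $\psi(\Omega)$, and define $K$ and $R$ as before.

{\it Step 1.} Let $|y|\le R$ and $H(t,\omega,p):=\sup_b[b\cdot p-L(t,\omega,b)]$. Under Wiener measure with initial law $\mu_\bx$, the quadratic BSDE
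\[
Y_t=\la y,\psi(X)\ra+\int_t^TH(r,X,Z_r)\,dr-\int_t^TZ_r\cdot dX_r
\]
has a solution with $Y$ bounded and $\int Z\cdot dX$ in BMO, with bounds depending only on $R$ and the data, see \cite{Kobylanski} and \cite[Chapter 7]{Zhang}. By Girsanov's theorem, the closed-loop drift $b^y:=\pa_pH(\cdot,Z)$ defines laws $\Q^y_{x_i}$, under which $\E\int|b^y|^2dt\le C$.

The law of each controlled particle is absolutely continuous with respect to Wiener measure, so the BSDE holds along it. This gives (\ref{verif}) and the bound on the quadratic variation of $M^y$, with $(Y_0,Z)$ in place of $(u^y_0,\pa_xu^y)$. Since $Y$ is bounded, localization gives $\E\cR^y<\infty$. For a single particle, the entropy of its law relative to $\Q^y_{x_i}$ is at most $\frac12\E\int|b-b^y|^2dt\le C\E\cR^y$. Pinsker's inequality then gives (\ref{stable}).

{\it Step 2.} The laws of controls with a given bound on $\E\int|b|^2dt$ form a tight family. Hence, for every $\e>0$, some finite rank projection $\Pi$ satisfies $\E|\Pi^\perp\psi(X)|^2\le\e$ for all of them. In particular, maximizing sequences are precompact in $\sE$. So Lemma \ref{lem-exist}, the lower bound, and (\ref{key}) hold as before.

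We use Bennett's inequality in Hilbert space \cite[Theorem 3.4]{Pinelis}. For independent centered $\xi_i$ with $|\xi_i|\le B$ and $\E|\xi_i|^2\le\e$, it states that
\[
\PP\Big(\Big|\frac1N\sum_i\xi_i\Big|\ge r\Big)\le2\exp\Big(-\frac{N\e}{B^2}\,h\Big(\frac{Br}\e\Big)\Big),\qquad h(x):=(1+x)\log(1+x)-x .
\]
Only $r\le B$ matters. Since $h(x)/x^2$ decreases, the exponent is then at most $-Nr^2\e B^{-4}h(B^2/\e)$. Moreover, $\e h(B^2/\e)\to\infty$ as $\e\to0$. Thus, for any prescribed $\Lambda>0$, we can choose $\Pi$ so that
\[
\E^{\otimes_i\Q^y_{x_i}}\exp\big(\Lambda N|\Pi^\perp(z^N-z^y)|^2\big)\le3\qquad\mbox{for all $N$, $\bx$ and $|y|\le R$}.
\]

{\it Step 3.} Given an $N$-particle control, let $I:=\sum_i\int_0^T[b^y_t(X^i)-b^i_t]\cdot dW^i_t$. Its quadratic variation satisfies $\la I\ra\le CN\cR^y$. Put
\[
U_1:=\exp\big(I-\tfrac12\la I\ra+\Lambda N|\Pi^\perp(z^N-z^y)|^2\big),\qquad U_2:=\exp\big(-I-\tfrac12\la I\ra\big).
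\]
Then $\E U_2\le1$. Girsanov's theorem, with localization and Fatou's lemma, gives $\E U_1\le3$. Also,
\[
\Lambda N|\Pi^\perp(z^N-z^y)|^2=\la I\ra+\log(U_1U_2).
\]
Fix $\Lambda$ so large that $K\la I\ra/(\Lambda N)\le\frac12\cR^y$. The sum of the last three terms in (\ref{key}) is then at most
\[
\Xi^\theta:=M^y-\tfrac12\cR^y+\frac K{\Lambda N}\log(U_1U_2).
\]
By H\"older's inequality, $\E e^{\lambda N\Xi^\theta}\le C$ for small $\lambda$. We conclude by (\ref{max}), as before.
\end{proof}

\subsection{Sharpness}
Take $d=1$, $\cS=\{\frac12\}$, $L=\frac12b^2$, $F=0$, $\bx=0$, and $G(m)=\phi(\int\cos x\,m(dx))$ with $\phi$ smooth. Let $S_N:=\frac1N\sum_i\cos X^i_T$, and let $\E_0$ denote the expectation for uncontrolled particles. Let $I$ be the Cram\'er transform of $\cos W_T$. It is smooth on $(-1,1)$ and vanishes at $\bar r:=\E\cos W_T$. By the Gibbs variational principle,
\begin{equation}\label{Gibbs}
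V^N(0)=\frac1N\log\E_0\,e^{N\phi(S_N)},\qquad V(\delta_0)=\sup_r\,[\phi(r)-I(r)],
\end{equation}
and the optimal law of the particles has a density proportional to $e^{N\phi(S_N)}$.

\begin{eg}\label{eg-sharp}
(i) Let $\chi\in C_c^\infty((-1,1);[0,1])$ be equal to $1$ on an open interval $O\ni\bar r$, and let $\phi:=\chi I$. Then
\[
V^N(0)-V(\delta_0)=\frac{\log N}{2N}+O\Big(\frac1N\Big).
\]
(ii) If $\phi(r):=-(r-\bar r)^2$, then $N[V^N(0)-V(\delta_0)]$ has a negative limit.
\end{eg}

\begin{proof}
In both cases $V(\delta_0)=0$. Part (ii) follows from (\ref{Gibbs}) and the central limit theorem.

For (i), let $r\in\mathop{\rm supp}\chi$. On $B_r:=[r-2N^{-1/2},r+2N^{-1/2}]$, the function $I$ lies above its tangent at $r$ and within $C/N$ of it. The exponential of $N$ times this tangent, evaluated at $S_N$, is the density of a product measure under which $S_N$ has mean $r$ and variance at most $1/N$. By Chebyshev's inequality, for large $N$,
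\[
\tfrac34\le\E_0\big[e^{NI(S_N)};\,S_N\in B_r\big]\le C .
\]
Consequently the measures $\nu_N(dr):=N^{-1/2}\E_0[e^{N\phi(S_N)};S_N\in dr]$ have bounded mass. Each of their weak limits has a density which is at most $C$ everywhere and at least $c$ on $O$. Now apply (\ref{Gibbs}).
\end{proof}

\section{Selection of optimal controls}\label{sect-select}

\subsection{The selection principle}
Fix $m\in\cP$, and let $\cM\subset\cD$ be the set of optimal flows starting from $m$. It is nonempty and compact by Lemma \ref{lem-exist}. The {\it adjoint state} of $z\in\cM$ is $u^z:=u^{\nabla\Phi(z)}$, that is, the solution of
\begin{equation}\label{adjoint}
\pa_tu+H(x,Du)+\delta_mF(z_t)=0,\qquad u_T=\delta_mG(z_T).
\end{equation}
Let $\xi^N=(\xi_1,\dots,\xi_N)$ be independent with law $m$. By the central limit theorem in Hilbert space, $\zeta_N:=\sqrt N(\mu_{\xi^N}-m)$ converges in law in $H^{-k}$ to a centered Gaussian variable $\zeta$, with $\mathop{\rm Var}\la\f,\zeta\ra=\mathop{\rm Var}\f(\xi_1)$.

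\begin{thm}\label{thm-select}
Let Assumption \ref{assum} hold, let $H\in C^\infty$, and let $m$ have full support.

(i) Almost surely, $z\mapsto\la u^z_0,\zeta\ra$ has a unique maximizer $z^*$ on $\cM$.

(ii) Consider any $N$-particle controls starting from $\xi^N$ with $J^N\ge\E V^N(\xi^N)-o(N^{-1/2})$. Then $(\zeta_N,z^N)$ converges in law to $(\zeta,z^*)$ in $H^{-k}\times C([0,T];\cP)$.

(iii) $\sqrt N\,[V^N(\xi^N)-V(m)]$ converges in law to $\max_{z\in\cM}\la u^z_0,\zeta\ra$, and the expectations converge.
\end{thm}

The proof occupies the next two subsections.

\begin{rem}
(i) If $\cM$ is finite, the weight of $z$ is the Gaussian measure of the normal cone at $u^z_0$ to the convex hull of the initial adjoint states, taken modulo constants. An optimizer has positive weight exactly when it gives a vertex of this polytope.

(ii) Suppose that all particles use the same closed-loop control, depending only on their own path, as in \cite[Section 3.2]{WZ}. By (\ref{C11}), the best reward from $\xi^N$ is then $V(m)+O(1/N)$. So the gain from central coordination is $N^{-1/2}\,\E\max_\cM\la u^z_0,\zeta\ra+o(N^{-1/2})$. By Proposition \ref{prop-UC} below, the coefficient is positive exactly when the optimizer is not unique. By the proof of Theorem \ref{thm-rate}, all but $O(N^{-1}\log N)$ of the gain is obtained by observing the population once, at time $0$.

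(iii) The smoothness of $H$ allows volatility control. For example, let $\cS$ be a ball with center $\Sigma_0$ and radius $r$, and let $L=\frac12|b|^2-(r^2-|\Sigma-\Sigma_0|^2)^{1/2}$. Then $H=\frac12|p|^2+\Sigma_0\cdot\gamma+r(1+|\gamma|^2)^{1/2}$.
\end{rem}

\subsection{A unique continuation property}

\begin{prop}\label{prop-UC}
Let Assumption \ref{assum} hold and $H\in C^\infty$. If $z,z'\in\cM$ and $u^z_0-u^{z'}_0$ is constant, then $z=z'$.
\end{prop}

\begin{proof}
{\it Step 1.} The difference $v:=u^z-u^{z'}$ solves
\[
\pa_tv+\tilde a\cdot Dv=\delta_mF(z'_t)-\delta_mF(z_t),\qquad \tilde a=(\tilde b,\tilde\Sigma):=\int_0^1\hat a(x,Du^{z'}+\theta Dv)\,d\theta .
\]
By Lemma \ref{lem-HJB} (ii) and (\ref{adjoint}), $\tilde a$ is bounded in $C^{k+2}$ and Lipschitz in $t$. Let $w$ be the vector of all space derivatives of $v$ of orders $1,\dots,k+2$, so that $w_0=0$. Apply (\ref{Duhamel}) to one particle using the feedback of $z'$, and take expectations. This gives
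\[
\|z_t-z'_t\|_{-s}\le C\int_0^t\sup_x|Dv_r|\,dr\le C\int_0^t\|w_r\|_0\,dr .
\]
Let $B_t\f:=\f-\mathop{\rm div}(\tilde\Sigma_t\pa_x\f)$. Differentiating the equation for $v$, we obtain
\begin{equation}\label{ineq}
\|\pa_tw-B_tw\|_0\le C\|w_t\|_1+C\int_0^t\|w_r\|_0\,dr .
\end{equation}

{\it Step 2.} The operator $B_t$ is self-adjoint, with $\la B_t\f,\f\ra\ge c\|\f\|_1^2$ and $|\la(\pa_tB_t)\f,\f\ra|\le C_0\la B_t\f,\f\ra$. Given $\Lambda>0$, put $\beta:=2(C_0+\Lambda)$ and $\omega(t):=\lambda e^{-\beta t}$, where $\lambda\ge e^{\beta T}$. We claim that, if $\eta_0=\eta_T=0$,
\begin{equation}\label{Carleman}
\int_0^Te^{2\omega}\|\pa_t\eta-B\eta\|_0^2\,dt\ge\Lambda\int_0^Te^{2\omega}\la B\eta,\eta\ra\,dt .
\end{equation}
Indeed, let $\f:=e^\omega\eta$ and $P:=B-\beta\omega$. The left side equals $\int\|\pa_t\f-P\f\|_0^2dt$. After an integration by parts, it is at least
\[
\int_0^T\Big[\|P\f\|_0^2+\beta^2\omega\|\f\|_0^2-C_0\la B\f,\f\ra\Big]dt .
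\]
Since $\omega\ge1$, the claim follows from
\[
\frac\beta2\la B\f,\f\ra=\frac\beta2\la P\f,\f\ra+\frac{\beta^2\omega}2\|\f\|_0^2\le\|P\f\|_0^2+\beta^2\omega\|\f\|_0^2 .
\]

{\it Step 3.} Fix $\tau<T$. Apply (\ref{Carleman}) to $\eta=\chi w$, where $\chi$ is a smooth function of time with $\chi=1$ on $[0,\tau]$ and $\chi(T)=0$. Since $\omega$ decreases,
\[
e^{2\omega(t)}\Big(\int_0^t\|w_r\|_0\,dr\Big)^2\le T\int_0^te^{2\omega(r)}\|w_r\|_0^2\,dr .
\]
Thus, for a large fixed $\Lambda$, the right side of (\ref{ineq}) is absorbed on $[0,\tau]$. We are left with
\[
\int_0^\tau e^{2\omega(t)}\|w_t\|_1^2\,dt\le C_\tau\,e^{2\omega(\tau)},
\]
where $C_\tau$ does not depend on $\lambda$. Letting $\lambda\to\infty$ gives $w=0$ on $[0,\tau)$. Hence the two feedbacks coincide, and $z=z'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-select}}
{\it Step 1.} The Gaussian process $z\mapsto\la u^z_0,\zeta\ra$ is continuous on $\cM$ by Lemma \ref{lem-HJB} (ii). By Proposition \ref{prop-UC} and the full support of $m$, its increment between any two distinct points has positive variance. A Gaussian process on a compact metric space with these two properties almost surely has a unique maximizer, by Kim \& Pollard \cite[Lemma 2.6]{KP}. This proves (i).

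{\it Step 2.} By (\ref{stable}), $J^y(\mu)=\Phi(z^y(\mu))-\la y,z^y(\mu)\ra+\la u^y_0,\mu\ra$. With (\ref{C11}) and (\ref{flowLip}), this gives, for $|y|\le R$,
\begin{equation}\label{envelope}
\big|J^y(\mu')-J^y(\mu)-\la u^y_0,\mu'-\mu\ra\big|\le C\|\mu'-\mu\|_{-k}\Big[\big|y-\nabla\Phi(z^y(\mu))\big|+\|\mu'-\mu\|_{-k}\Big].
\end{equation}
Consider deterministic $\mu_N\in\cP$ with $\sqrt N(\mu_N-m)\to\bar\zeta$ in $H^{-k}$, and put $\bar w:=\max_\cM\la u^z_0,\bar\zeta\ra$. Use (\ref{envelope}) with $\mu=m$, $\mu'=\mu_N$ and $y=\nabla\Phi(z)$, $z\in\cM$. We obtain
\begin{equation}\label{liminf}
\liminf_N\sqrt N\,[V(\mu_N)-V(m)]\ge\bar w .
\end{equation}
Now let $|y_N|\le R$ satisfy
\begin{equation}\label{near}
\sqrt N\,[V(\mu_N)-J^{y_N}(\mu_N)]+\big|y_N-\nabla\Phi(z^{y_N}(\mu_N))\big|\to0 .
\end{equation}
Such sequences exist by Lemma \ref{lem-exist}. Use (\ref{envelope}) with $\mu=\mu_N$ and $\mu'=m$ to get
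\begin{equation}\label{expansion}
\sqrt N\,[V(\mu_N)-V(m)]=\sqrt N\,[J^{y_N}(m)-V(m)]+\la u^{y_N}_0,\bar\zeta\ra+o(1).
\end{equation}
The first term on the right is nonpositive, and by (\ref{liminf}) it is bounded. So $J^{y_N}(m)\to V(m)$. By Lemma \ref{lem-exist} and (\ref{flowLip}), every subsequence has a further subsequence along which $z^{y_N}(m)$ and $z^{y_N}(\mu_N)$ converge to some $z\in\cM$. Then $y_N\to\nabla\Phi(z)$, and so $u^{y_N}_0\to u^z_0$ in $H^k$. Comparing (\ref{liminf}) and (\ref{expansion}), we find
\begin{equation}\label{limit}
\la u^z_0,\bar\zeta\ra=\bar w,\qquad \sqrt N\,[V(\mu_N)-V(m)]\to\bar w .
\end{equation}
If the maximizer $z^*(\bar\zeta)$ is unique, it follows that $z^{y_N}(\mu_N)\to z^*(\bar\zeta)$.

{\it Step 3.} Assume this uniqueness. Let $\mu_N=\mu_{\bx^N}$, and consider controls starting from $\bx^N$ with $J^N\ge V^N(\bx^N)-o(N^{-1/2})$. By Theorem \ref{thm-rate}, $J^N\ge V(\mu_N)-o(N^{-1/2})$. Let $y_N$ be given by Proposition \ref{prop-main}. Since $N^{-1}\log N=o(N^{-1/2})$, inequality (\ref{main}) shows that (\ref{near}) holds in probability and that $|z^N-z^{y_N}(\mu_N)|\to0$ in probability. By Step 2, $z^N\to z^*(\bar\zeta)$ in probability in $\sE$.

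{\it Step 4.} In the setting of (ii), let $e_N(\xi^N)\ge0$ be the optimality gap conditionally on $\xi^N$. Then $\sqrt Ne_N(\xi^N)\to0$ in probability. By Skorokhod's theorem, we may realize the samples so that $\zeta_N\to\zeta$ and $\sqrt Ne_N(\xi^N)\to0$ almost surely. Step 3, applied conditionally on $\xi^N$, proves (ii) with $\sE$ in place of $C([0,T];\cP)$. The flows are tight in the latter space, because $\frac1N\sum_i\E\int|b^i|^2dt$ is bounded. This proves (ii).

The convergence in law in (iii) follows from (\ref{limit}) and Theorem \ref{thm-rate}. By (\ref{envelope}), $V$ is Lipschitz for $\|\cdot\|_{-k}$. Since $\E\|\zeta_N\|_{-k}^2\le C$, the expectations converge as well. \qed

\subsection{An example without convergence}
The support condition in Theorem \ref{thm-select} cannot be dropped, and the theorem does not extend to path dependent rewards.

\begin{eg}
In the setting of (\ref{Gibbs}), there is $\phi\in C^\infty$ for which the optimal law of $S_N$ does not converge. If $\cos X^i_T$ is replaced by $\cos(X^i_T-X^i_0)$, this happens for every initial law.
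\end{eg}

\begin{proof}
Keep the notation of Example \ref{eg-sharp}. Take $\phi=\chi I-\omega$, where $\omega\ge0$ is smooth and vanishes exactly on two disjoint nondegenerate closed intervals $O_0,O_1\subset O$. Fix a continuous $\f$ with values in $[0,1]$, equal to $j$ near $O_j$. The optimal law of $S_N$ is proportional to $e^{-N\omega}\nu_N$. By the bounds on the limits of $\nu_N$, we have $\E\f(S_N)>2/3$ for all large $N$ if $|O_0|/|O_1|$ is small enough. Likewise, $\E\f(S_N)<1/3$ for all large $N$ if $|O_1|/|O_0|$ is small enough.

Either interval can be shrunk as much as we like by adding to $\omega$ a nonnegative smooth function which is arbitrarily small. Do this alternately for $O_0$ and $O_1$. At step $n$, choose $N_n>N_{n-1}$ for which the corresponding inequality holds. Take the $n$-th addition smaller than $2^{-n}$ in $C^n$, and small enough to preserve the inequalities at $N_1,\dots,N_{n-1}$. The limit $\omega$ is smooth, and $\E\f(S_{N_n})$ is alternately at least $2/3$ and at most $1/3$. For the last statement, note that the problem for the increments does not depend on the initial states.
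\end{proof}

\section{Control problems with common noise}\label{sect-common}

Consider $dX^i_t=b^i_t\,dt+dW^i_t+\sigma_0\,dW^0_t$. Subtracting $\sigma_0W^0$ from all the states removes the common noise from the dynamics and makes the data random. We therefore take $dX^i_t=b^i_t\,dt+dW^i_t$, and allow any adapted dependence of the data on $W^0$. Let $(\cF^0_t)$ be the filtration of $W^0$, and let $H_t(x,p):=\sup_b[b\cdot p-L_t(x,b)]$.

\begin{assum}\label{assum-common}
$L_t$ and $F_t$ are $(\cF^0_t)$-progressively measurable, and $G$ is $\cF^0_T$-measurable. With deterministic constants, the following hold.

(i) Assumption \ref{assum} is satisfied with $\cS=\{\frac12I\}$ for every $s$, and $F_t$, $G$, $\|\delta_mF_t\|_s$, $\|\delta_mG\|_s$, $L_t(\cdot,0)$, $\pa_bL_t(\cdot,0)$ are bounded.

(ii) $L_t$ is Lipschitz in $x$ uniformly in $b$, and $H_t$ is smooth, each derivative being bounded for bounded $p$.
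\end{assum}

In $V^N$ the controls are adapted to the filtration $(\cF_t)$ of $(W^0,\dots,W^N)$. In $V$ they are adapted to $(X_0,W,W^0)$, the flow $z_t$ is the conditional law of $X_t$ given $\cF^0_t$, and the reward is $\E\Phi(z)-\ell$.

\begin{thm}\label{thm-common}
Under Assumption \ref{assum-common}, for every $\e>0$ and all $N$ and $\bx$,
\[
-\frac CN\le V^N(\bx)-V(\mu_\bx)\le\frac{C_\e}{N^{1-\e}} .
\]
\end{thm}

The lower bound follows as in Theorem \ref{thm-rate}, by using conditionally independent copies of a mean field control. For the upper bound, fix an $N$-particle control starting from $\bx$. We may assume that $|b^i|\le B$ for a constant $B$. Indeed, replacing $b^i$ by $b^i\mathbf 1_{\{|b^i|\le B\}}$ moves the particle by at most $\int|b^i|\mathbf 1_{\{|b^i|>B\}}dt$. For $B$ large, the quadratic saving in $L$ outweighs this displacement.

From now on $\e\in(0,1)$ is fixed, $N$ is large, and the constants may depend on $\e$. Set
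\[
j_0:=\lceil1/\e\rceil,\qquad n_0:=j_0+k+2,\qquad n:=n_0+j_0,\qquad s:=n+2k+5 .
\]

\subsection{Revealing the idiosyncratic noise}
Let $\cH_t:=\cF^0_t\vee\sigma(W^i_r:r\le T,\ 1\le i\le N)$, and let $(\cdot,\cdot)_{-s}$ be the inner product of $H^{-s}$.

\begin{lem}\label{lem-reveal}
There are $(\cH_t)$-adapted $z$, $y=(f,g)$ and $u$, with $z_t\in\cP$ and $u_t$ uniformly bounded in $C^{n+2}$, such that
\begin{equation}\label{ycommon}
y=\nabla\Phi(z^N)-2K(z-z^N),
\end{equation}
the process $u_t+\int_0^t[\frac12\Delta u_r+H_r(\cdot,\pa_xu_r)+f_r]dr$ is an $(\cH_t)$-martingale, $u_T=g$, and
\begin{equation}\label{reduce}
J^N-V(\mu_\bx)\le\E\Big[\la y,z^N\ra-\ell^N-\la u_0,\mu_\bx\ra-K|z-z^N|^2\Big].
\end{equation}
\end{lem}

\begin{proof}
{\it Step 1.} Let $y=(f,g)$ be $(\cH_t)$-adapted and uniformly bounded in $H^s$. With $P_t$ the heat semigroup, consider
\[
u_t=\E\Big[P_{T-t}g+\int_t^TP_{r-t}\big(f_r+H_r(\cdot,\pi(\pa_xu_r))\big)dr\,\Big|\,\cH_t\Big],
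\]
where $\pi$ is smooth, compactly supported, and equal to the identity on a large ball. Since $P_t$ gains one derivative at the cost $Ct^{-1/2}$, Picard iteration gives a solution bounded in $C^1$. By induction and the singular Gronwall lemma it is bounded in $C^{n+2}$; compare \cite[Chapter 4]{CDLL}. The Feynman--Kac formula for the equation of $\pa_xu$ gives
\[
|\pa_xu|\le\sup|\pa_xg|+T\sup\big(|\pa_xf|+|\pa_xH|\big).
\]
So $\pi$ is inactive if the ball is large enough.

Consider mean field controls starting from $\mu_\bx$ which observe $(\cH_t)$ and have their own independent noise and randomization. Their flows are conditional laws given $\cH_t$. Let $(z^y,\ell^y)$ correspond to the feedback $\pa_pH_t(\cdot,\pa_xu_t)$. The It\^o--Wentzell formula and (\ref{Duhamel}), applied conditionally on $\cH_T$, give the analogue of (\ref{stable}):
\begin{equation}\label{stable2}
\E\la y,z\ra-\ell+c\,\E|z-z^y|^2\le\E\la u_0,\mu_\bx\ra=\E\la y,z^y\ra-\ell^y .
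\end{equation}

{\it Step 2.} Over these controls, maximize $\E[\la\nabla\Phi(z^N),z\ra-K|z-z^N|^2]-\ell$. The attainable set is convex. By strong concavity, the flows of a maximizing sequence converge in mean square to some $z$, and the costs converge to some $\ell$. Define $y$ by (\ref{ycommon}). It is adapted and uniformly bounded in $H^s$. As in Lemma \ref{lem-exist}, (\ref{stable2}) gives $(z,\ell)=(z^y,\ell^y)$.

For each fixed value of $(W^1,\dots,W^N)$, the feedback is adapted to $W^0$, and $W^0$ is independent of these noises. Hence $\E\Phi(z)-\ell\le V(\mu_\bx)$. On the other hand, (\ref{C11}) and (\ref{ycommon}) give
\[
\Phi(z)\ge\Phi(z^N)+\la y,z-z^N\ra+K|z-z^N|^2 .
\]
With the equality in (\ref{stable2}), this proves (\ref{reduce}).
\end{proof}

\subsection{An anticipating correction of the empirical measure}
Since $u$ anticipates the $W^i$, we cannot apply It\^o's formula to $u_t(X^i_t)$. We remove the martingale part of $\mu^N$ instead. Put $h(t):=\min(t/2,N^{-\e})$ and, for $t\le r$,
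\[
\chi(t,r):=\Big(1-\frac{r-t}{h(r)}\Big)^+,\qquad X^i_{t,r}:=X^i_t+W^i_r-W^i_t .
\]
Define random distributions $\Gamma_t$ and $\Gamma'_t$ by
\begin{align*}
\la\f,\Gamma_t\ra&:=\frac1N\sum_i\int_t^T\chi(t,r)\,\pa_x\f(X^i_{t,r})\cdot dW^i_r,\\
\la\f,\Gamma'_t\ra&:=\frac1N\sum_i\int_t^T\Big[\pa_t\chi(t,r)\,\pa_x\f(X^i_{t,r})+\chi(t,r)\,\pa_{xx}\f(X^i_{t,r})\,b^i_t\Big]\cdot dW^i_r .
\end{align*}
They are $\cH_t$-measurable and have conditional mean zero given $\cF_t$. Also $\Gamma_0=\Gamma_T=0$. On the support of $\chi$ we have $r-t\le2h(t)$, and $|\pa_t\chi|\le1/h(t)$. Thus
\begin{equation}\label{crude}
\E\|\Gamma_t\|_{-k-2}^2\le\frac{Ch(t)}N,\qquad \E\|\Gamma'_t\|_{-k-2}^2\le\frac C{Nh(t)} .
\end{equation}
Note that $\pa_tX^i_{t,r}=b^i_t$, $\chi(0,r)=0$, and $\chi(r,r)=1$. The stochastic Fubini theorem therefore gives
\[
\int_0^t\la\f,\Gamma'_r\ra dr=\la\f,\Gamma_t\ra+\frac1N\sum_i\int_0^t\pa_x\f(X^i_r)\cdot dW^i_r .
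\]
So $\mu^N+\Gamma$ is absolutely continuous in $H^{-k-2}$, with
\begin{equation}\label{ac}
\frac d{dt}\la\f,\mu^N_t+\Gamma_t\ra=\frac1N\sum_i\Big[\frac12\Delta\f+b^i_t\cdot\pa_x\f\Big](X^i_t)+\la\f,\Gamma'_t\ra .
\end{equation}

To estimate the correction, fix $t>0$, write $h=h(t)$, and introduce the random seminorm
\[
[\f]^2:=\frac1N\sum_i\sum_{j=0}^{j_0}h^j\big|\pa_x^j\f(X^i_{t-h})\big|^2 .
\]

\begin{lem}\label{lem-sample}
Let $\f$ be any random function such that $\|\f\|_n$ is bounded by a constant. Then
\begin{align}
h\,\E|\la\f,\Gamma'_t\ra|+\E|\la\f,\Gamma_t\ra|&\le C\big(hN^{d\e-1}\big)^{1/2}\big(\E[\pa_x\f]^2+N^{-1}\big)^{1/2},\label{noise}\\
\E[\f]^2&\le C\,\E\la|\f|^2,\mu^N_t\ra+CN^{d\e-1}\log N .\label{sample}
\end{align}
\end{lem}

\begin{proof}
Let $\mathcal T$ be the space of trigonometric polynomials of degree at most $N^\e$. Its dimension is at most $CN^{d\e}$, and $\f$ is within $C/N$ of its projection on $\mathcal T$ in $H^{n_0}\subset C^{j_0+2}$. In view of (\ref{crude}), we may assume that $\f\in\mathcal T$. Note also that $h^{j_0}\le1/N$.

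{\it Step 1.} Let $\|e\|_*^2:=[\pa_xe]^2+N^{-1}\|e\|_{n_0}^2$, an $\cF_{t-h}$-measurable Euclidean norm on $\mathcal T$. On the support of $\chi$, the conditional moments of $h^{-1/2}(X^i_{t,r}-X^i_{t-h})$ are bounded. For $\cF_{t-h}$-measurable $e$, Taylor's formula at $X^i_{t-h}$ and the It\^o isometry therefore give
\[
\E\big[h^2\la e,\Gamma'_t\ra^2+\la e,\Gamma_t\ra^2\,\big|\,\cF_{t-h}\big]\le\frac{Ch}N\|e\|_*^2 .
\]
Sum this over an $\cF_{t-h}$-measurable orthonormal basis of $(\mathcal T,\|\cdot\|_*)$. Expanding $\f$ in that basis and using the Cauchy--Schwarz inequality, we obtain (\ref{noise}).

{\it Step 2.} Let $e$ be deterministic and bounded in $H^{n_0}$. Let $A_i^2$ be the $i$-th term of $N[e]^2$, so that $A_i\le C$. Consider the Taylor polynomial of order $j_0$ of $x\mapsto e(X^i_{t-h}+\sqrt h\,x)$. By equivalence of norms on polynomials, its modulus is at least $cA_i$ on some ball of fixed radius centered in the unit ball.

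Now $h^{-1/2}(X^i_t-X^i_{t-h})$ differs from the standard Gaussian vector $h^{-1/2}(W^i_t-W^i_{t-h})$ by at most $B\sqrt h$. Hence, given $\cF_{t-h}$, there are independent events $E_i$ of probability at least $c$ such that
\[
|e(X^i_t)|^2\ge cA_i^2\mathbf 1_{E_i}-C/N .
\]
Since the $A_i$ are bounded, it follows that
\[
\E\exp\Big(cN[e]^2-N\la|e|^2,\mu^N_t\ra\Big)\le C .
\]
The relevant ball of $\mathcal T$ has a $1/N$-net for $\|\cdot\|_{n_0}$ whose cardinality has logarithm at most $CN^{d\e}\log N$. Taking the maximum over this net as in (\ref{max}) proves (\ref{sample}).
\end{proof}

\subsection{Proof of Theorem \ref{thm-common}}
Apply the product rule to $\la u_t,\mu^N_t+\Gamma_t\ra$ in the filtration $(\cH_t)$. By (\ref{ac}) there is no covariation term. Substituting the result in (\ref{reduce}), we get
\begin{align}
J^N-V(\mu_\bx)\le\int_0^T\E\Big[&\la u_t,\Gamma'_t\ra-\big\la\tfrac12\Delta u_t+H_t(\cdot,\pa_xu_t)+f_t,\Gamma_t\big\ra\nonumber\\
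&-\frac1N\sum_iQ_t\big(X^i_t,b^i_t,\pa_xu_t(X^i_t)\big)-K\|z_t-\mu^N_t\|_{-s}^2\Big]dt,\label{final}
\end{align}
where $Q_t(x,b,p):=H_t(x,p)-b\cdot p+L_t(x,b)$. By (\ref{crude}), the interval $[0,1/N]$ contributes at most $C/N$. Fix $t\ge1/N$, and put
\[
\bar u:=\E[u_t\,|\,\cF_t],\qquad v:=\pa_x(u_t-\bar u).
\]

Both $X^i_t$ and $\pa_bL_t(X^i_t,b^i_t)$ are $\cF_t$-measurable. So (\ref{gap}), the minimizing property of conditional expectation, and (\ref{sample}) give
\begin{equation}\label{gain}
\frac1N\sum_i\E\,Q_t\big(X^i_t,b^i_t,\pa_xu_t(X^i_t)\big)\ge c\,\E\la|v|^2,\mu^N_t\ra\ge c\,\E[v]^2-CN^{d\e-1}\log N .
\end{equation}
Next, $\delta_mF_t(\mu^N_t)$ is $\cF_t$-measurable. By (\ref{ycommon}) and (\ref{crude}),
\[
-\E\la f_t,\Gamma_t\ra=2K\,\E(z_t-\mu^N_t,\Gamma_t)_{-s}\le K\,\E\|z_t-\mu^N_t\|_{-s}^2+C/N .
\]
Since $\Gamma_t$ and $\Gamma'_t$ are conditionally centered, the remaining terms of (\ref{final}) equal
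\[
\E\la u_t-\bar u,\Gamma'_t\ra-\E\la\f,\Gamma_t\ra,\qquad
\f:=\tfrac12\mathop{\rm div}v+v\cdot\int_0^1\pa_pH_t(\cdot,\pa_x\bar u+\theta v)\,d\theta .
\]
Leibniz's rule and $h^{j_0}\le1/N$ give $[\pa_x\f]^2\le Ch^{-2}([v]^2+N^{-1})$. By (\ref{noise}), these terms are therefore at most
\[
C\big(N^{d\e-1}/h\big)^{1/2}\big(\E[v]^2+N^{-1}\big)^{1/2}.
\]
Young's inequality and (\ref{gain}) now bound the integrand in (\ref{final}) by $CN^{d\e-1}(h(t)^{-1}+\log N)$. Since $\int_{1/N}^Th(t)^{-1}dt\le CN^\e$, we conclude that
\[
J^N-V(\mu_\bx)\le CN^{(d+1)\e-1}.
\]
As the control and $\e$ were arbitrary, the theorem follows. \qed

\end{document}
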